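# RATIONAL PLANE CURVES WITH NINE ASSIGNED MULTIPLE POINTS

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
   - 1.1. Notation and definitions
   - 1.2. The enumerative statement
   - 1.3. The main results
2. Specializing the nine points: description of the limits
   - 2.1. The family of surfaces
   - 2.2. Limits of rational curves
3. Specializing the nine points: local geometry
   - 3.1. Statement of results
   - 3.2. Deformation spaces of chains
   - 3.3. The curve as a graph
   - 3.4. Locating the double points
4. Proofs of the main results

References

## 1. Introduction

This paper concerns rational plane curves with assigned multiplicities at nine general points. We prove that the rigid ones, those of anticanonical degree one, have only nodes on the blow-up of the plane at these points. It follows that every genus zero Gromov–Witten invariant of this surface with point conditions is an actual number of curves. This is Theorem 1.1.

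The question goes back to Göttsche and Pandharipande [GP], who in 1996 computed the invariants of the plane blown up at any number of points. They showed that each invariant counts finitely many curves, possibly with multiplicities. They also showed that each curve counts once if the curves move, or if one of the assigned multiplicities is 1 or 2, and they settled all cases with at most eight points. In the remaining cases the curve is rigid, so a cusp cannot be removed by moving it, and a curve with a cusp would count more than once. For nine points Bryan and Leung [BL] found that the invariants of the rigid classes are the coefficients of $\prod(1-q^m)^{-12}$; Ionel and Parker [IP] gave another proof. The criterion of [GP] reaches only the terms up to $q^3$. The closest earlier result to ours is Xi Chen's theorem [C] that rational curves in the primitive class of a general K3 surface are nodal.

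We work over $\mathbb C$. As in [GP], where the idea is credited to Kollár and to Caporaso and Harris, we place the points on a smooth cubic. We then slide the ninth point until the nine become the base points of a pencil. Our curves tend to a section of an elliptic fibration plus multiples of its nodal fibers. This degeneration comes from [BL], as does the passage to the universal cover of a nodal fiber. Its use to control singularities, on K3 surfaces, is due to Chen.

Our contribution is an explicit description of the nearby curves. On the universal cover of a neighborhood of the fiber, each becomes the graph of a function of one variable, which rules out cusps. From the zeros and poles of this function we locate as many double points as the genus formula allows, which rules out all other singularities but nodes.

**1.1. Notation and definitions.** Let $X_r$ be the blow-up of $\mathbb P^2$ at $r$ general points, with line class $H$, exceptional classes $E_i$ and canonical class $K$. Let $d>0$, and let $\alpha=(a_1,\dots,a_r)$ be nonnegative integers with
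$$e=3d-\sum a_i-1\ge 0.$$
We write $N_{d,\alpha}$ for the genus zero Gromov–Witten invariant of the class $dH-\sum a_iE_i$ with $e$ point conditions. We call it *enumerative* if the stable maps of this class through $e$ general points are immersions of $\mathbb P^1$, birational onto their images, and their number is $N_{d,\alpha}$.

When $r=9$, the letter $\beta$ will denote a class with $-K\cdot\beta=1$, and
$$n=(\beta^2+1)/2$$
will be its arithmetic genus. The basic examples are the classes $\beta_n=E_9-nK$. Rational curves are understood to be reduced and irreducible.

**1.2. The enumerative statement.**

**Theorem 1.1.** *If at most nine of the $a_i$ exceed $2$, then $N_{d,\alpha}$ is enumerative. In particular, for $n\ge1$ let $N_n$ be the number of rational plane curves of degree $3n$ having multiplicity $n$ at eight general points and multiplicity $n-1$ at a ninth. Then*
$$1+\sum_{n\ge1}N_nq^n=\prod_{m\ge1}(1-q^m)^{-12}.$$

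The first values are as follows.

| $n$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|
| $N_n$ | 12 | 90 | 520 | 2535 | 10908 | 42614 | 153960 |

*Remarks.* 1. The value of the invariants is the theorem of Bryan and Leung. What is new is that they count distinct curves for $n\ge4$.

2. Every $(-1)$-curve $E$ on $X_9$ has $E\cdot\beta_n\ge n-1$. So for $n\ge4$ no Cremona transformation based at the nine points produces a multiplicity $1$ or $2$.

3. We prove nothing about rigid classes with ten or more multiplicities, all at least $3$. As far as we know, the question remains open in general for these.

**1.3. The main results.** Theorem 1.1 comes from a statement about singularities.

**Theorem 1.2.** *Let $-K\cdot\beta=1$. For a nonempty Zariski open set of configurations of nine points, every genus zero stable map of class $\beta$ to the blow-up is the normalization of a rational curve whose singularities are exactly $n$ ordinary nodes.*

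The proof also identifies the individual curves. Let $X_0$ be the blow-up of the base points of a general pencil of cubics, and let $F^1,\dots,F^{12}$ be its singular fibers. Let $X_t$ be obtained by moving the ninth point along a smooth member of the pencil. The class $\beta+nK$ is represented by a section $S$ of $X_0$.

**Theorem 1.3.** *For small $t\neq0$, the rational curves of class $\beta$ on $X_t$ correspond bijectively to the $12$-tuples of partitions $(\lambda^1,\dots,\lambda^{12})$ of total size $n$. As $t\to0$, the curve attached to such a tuple tends to $S+\sum|\lambda^j|F^j$. Its nodes near $F^j$ are indexed by the boxes of $\lambda^j$.*

For example, take $n=4$ and sort the curves according to the multiplicities $(4)$, $(3,1)$, $(2,2)$, $(2,1,1)$, $(1,1,1,1)$ of the fibers in their limits. We find
$$2535=60+396+264+1320+495.$$
Partitions already occur in [BL], where they index the contributions to the virtual count on $X_0$.

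In Section 2 we describe the limits of our curves. Section 3 contains the analysis near one nodal fiber, and in Section 4 we combine the twelve fibers.

## 2. Specializing the nine points: description of the limits

**2.1. The family of surfaces.** Let $p_1,\dots,p_9$ be the base points of a general pencil of cubics. The blow-up $X_0$ is an elliptic surface with fiber class $-K$. All its fibers are reduced and irreducible, and each of the twelve singular fibers has one node.

Fix a smooth cubic $G$ of the pencil. Let $t\mapsto p_9(t)$, for $t$ in a small disc $\Delta$, be a local parametrization of $G$ at $p_9$. Blowing up $p_1,\dots,p_8,p_9(t)$ gives a smooth family $\mathcal X\to\Delta$. Let $G_t\subset X_t$ be the proper transform of $G$; it is an anticanonical curve. A 2-form on $\mathbb P^2$ with a simple pole along $G$ induces a nowhere vanishing relative holomorphic 2-form $\omega$ on the complement of the curves $G_t$.

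**Lemma 2.1.** *The class $\beta+nK$ is that of a section $S$ of $X_0$. Every effective divisor of class $\beta$ on $X_0$ is the sum of $S$ and $n$ fibers, not necessarily distinct.*

*Proof.* An effective divisor of degree one on the fibers is the sum of a section and $j\ge0$ fibers. Sections have self-intersection $-1$, so such a divisor has self-intersection $2j-1$.

The class $s=\beta+nK$ satisfies $s^2=s\cdot K=-1$. The class $K-s$ has negative degree on the fibers, so $s$ is effective by Riemann–Roch. For this class $j=0$, so it is represented by a section $S$. For $\beta$ we have $j=n$. The section occurring in a divisor of class $\beta$ therefore has class $s$, and it equals $S$ because $s^2<0$. ∎

**Lemma 2.2.** *For $t$ outside a countable subset of $\Delta$, every rational curve in $X_t$ meets $G_t$, and every genus zero stable map of class $\beta$ has smooth source.*

*Proof.* By semicontinuity, each class is effective either for all $t$ or for a discrete set of $t$. Discarding countably many values, we may assume that every class effective on $X_t$ is effective on $X_0$. We may also assume that
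$$\mathcal O_{G_t}(-K)\cong\mathcal O_G(p_9-p_9(t))$$
is not torsion.

A curve disjoint from $G_t$ has anticanonical degree zero. Its class is effective on $X_0$, so it is $-jK$ with $j>0$. But then $\mathcal O_{G_t}(-jK)$ is trivial, a contradiction.

Thus each nonconstant component of a genus zero stable map has positive anticanonical degree. A map of class $\beta$ has only one such component. It has no contracted components either, since one of them would be an unstable leaf of the dual tree. ∎

Since $\beta$ is indivisible, a map of class $\beta$ with smooth source is birational onto its image.

**2.2. Limits of rational curves.** We allow a finite base change of $\Delta$, and keep the name $t$ for the parameter. Let $f:\mathcal C\to\mathcal X$ be a family of genus zero stable maps of class $\beta$. By Lemma 2.2, the source $C_t$ is smooth for all small $t\ne0$.

By Lemma 2.1, one component $\tilde S$ of $C_0$ maps isomorphically onto $S$, and the others map into fibers. Let $T$ be a connected component of the union of these other components. It is a tree of rational curves meeting $\tilde S$ at one point. By stability it is not contracted, so it maps onto a fiber, which must be one of the $F^j$. Different trees are attached at different points of $\tilde S$, and so map to different fibers. The degrees of the trees over their fibers add up to $n$.

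Away from the trees, $C_0$ is smooth and $f_0$ is an immersion. It remains to study $f$ near a tree.

## 3. Specializing the nine points: local geometry

**3.1. Statement of results.** Let $F$ be one of the nodal fibers. Choose a neighborhood $\mathcal U\subset\mathcal X$ of $F$ that deformation retracts onto $F$ and misses the curves $G_t$. We need two facts about it:

- (a) $\mathcal U$ carries a nowhere vanishing relative holomorphic 2-form $\omega$.
- (b) There are arbitrarily small $t$ for which $\mathcal U\cap X_t$ contains no compact rational curve.

Both follow from Section 2.1 and survive base change.

A *Maya diagram* will mean a set $M\subset\mathbb Z$ such that the numbers
$$P_i=\#\{m\in M: m\ge i\},\qquad Q_i=\#\{l\notin M: l<i\}$$
are finite and $P_0=Q_0$. Then $Q_i-P_i=i$ for all $i$. An *inversion* of $M$ is a pair $l<m$ with $l\notin M$ and $m\in M$. The usual correspondence $M=\{\lambda_j-j: j\ge1\}$ identifies Maya diagrams with partitions, and inversions with boxes.

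The number of inversions is
$$\sum_{m\in M,\ m\ge0}m\;+\sum_{l\notin M,\ l<0}|l|.\tag{1}$$
Indeed, put $P=P_0$. There are $\sum m-\binom P2$ inversions with $l\ge0$, there are $\sum|l|-P-\binom P2$ with $m<0$, and there are $P^2$ others.

In Section 3.2 we attach to $F$ a holomorphic function $\epsilon(t)\not\equiv0$ with $\epsilon(0)=0$. The following statements hold for all small $t\ne0$.

**Proposition 3.1.** *Let $f$ be as in Section 2.2, with a tree $T$ of degree $k$ over $F$. There are a neighborhood $\mathcal D\subset\mathcal C$ of $T$ and a holomorphic function $x$ on $\mathcal D$ such that $x$ identifies $\mathcal D_t$ with a disc, and $f_t$ is an immersion on $\mathcal D_t$. The map $T\to F$, together with an ordering of the branches at the node of $F$, determines a Maya diagram $M$ with $k$ inversions.*

**Proposition 3.2.** *Let $f$ and $f'$ be two such families, possibly equal, with diagrams $M$ and $M'$ at $F$. Suppose that $l<m$, $l\notin M$ and $m\in M'$. Then there are points $z_t\in\mathcal D_t$ and $z'_t\in\mathcal D'_t$ with $f_t(z_t)=f'_t(z'_t)$, such that*
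$$x(z_t)/\epsilon\to l,\qquad x(z'_t)/\epsilon\to m\qquad\text{as }t\to0.$$

Here $x$ and $M$ are the ones constructed in Section 3.3.

**3.2. Deformation spaces of chains.** Let $\tilde{\mathcal U}\to\mathcal U$ be the universal cover. The preimage of $F$ is a chain of smooth rational curves $F_i$, $i\in\mathbb Z$. A generator $\sigma$ of the covering group takes $F_i$ to $F_{i+1}$; choosing it amounts to ordering the branches at the node. By (a) and adjunction, $F_i^2=-2$ in the central fiber. Put $N=n+2$ and
$$\Gamma=\bigcup_{-N<i\le N}F_i.$$

We recall the standard deformation of such a chain. Given complex numbers $c=(c_{-N},\dots,c_N)$, let $Y(c)$ be the surface glued from planes $U_i$ with coordinates $(u_i,v_i)$, for $-N\le i\le N$, by the rules
$$u_{i+1}=1/v_i,\qquad c_{i+1}+u_{i+1}v_{i+1}=c_i+u_iv_i.$$
The function $x=c_i+u_iv_i$ and the form $du_i\wedge dv_i$ are globally defined. Each $u_i$ extends to a morphism to $\mathbb P^1$, and
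$$u_{i+1}=u_i/(x-c_i).\tag{2}$$
If the $c_i$ are distinct, the fiber of $x$ over $c_i$ is the union of the two axes of $U_i$. Every other fiber is a copy of $\mathbb C^*$, on which each $u_i$ is a coordinate.

The surface $Y(0)$ is the minimal resolution of an $A_{2N}$ singularity. Its exceptional curves are the closures of the $u_i$-axes, for $-N<i\le N$. The family $Y(c)$ is the simultaneous resolution of Brieskorn and Tyurina, and it is versal for deformations of the germ of $Y(0)$ along the exceptional chain ([B], [T], [L]; see also [KM]). We use this in the following form.

*A neighborhood of $\Gamma$ in $\tilde{\mathcal U}$ is isomorphic, over $\Delta$, to a neighborhood of the exceptional chain in a family $Y(c(t))$, where the $c_i(t)$ are holomorphic and vanish at $0$.*

Fix such an isomorphism, taking $F_i$ to the closure of the $u_i$-axis. The point $o_i=F_i\cap F_{i+1}$ is then the origin of $U_i$ at $t=0$. Subtracting $c_0$ from all the $c_i$, we may assume $c_0=0$. We set $\epsilon=c_1$.

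**Lemma 3.3.** *The function $\epsilon$ is not identically zero, and $c_i/\epsilon\to i$ as $t\to0$.*

*Proof.* For $-N<i\le N$, let $\Sigma_i(t)\subset Y(c(t))$ be the 2-sphere parametrized by $u=u_i\in\mathbb P^1$ and given by
$$v_i=(c_{i-1}-c_i)\frac{\bar u}{1+|u|^2}.$$
It is smooth at $u=\infty$, where its equation becomes
$$u_{i-1}=(c_i-c_{i-1})\frac{\bar v_{i-1}}{1+|v_{i-1}|^2}.$$
It varies continuously with $t$, and $\Sigma_i(0)=F_i$.

Write $\omega=\rho\,du_i\wedge dv_i$. The function $\rho$ is a holomorphic unit near $\Gamma$, so it has a constant value $\rho_0\neq0$ on $\Gamma$. Hence
$$\int_{\Sigma_i(t)}\omega=(c_{i-1}-c_i)\int\frac{\rho\,du\wedge d\bar u}{(1+|u|^2)^2}=2\pi\sqrt{-1}\,(c_i-c_{i-1})(\rho_0+o(1)).$$
Under a $C^\infty$ trivialization of $\mathcal X$ near $F$, the images of all these spheres in $\mathcal U\cap X_t$ have the homology class of $F$. The left side is therefore independent of $i$, and $c_i-c_{i-1}=\epsilon\,(1+o(1))$.

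If $\epsilon$ vanished identically, $\Sigma_1(t)$ would be a holomorphic curve for all small $t$. Its image in $\mathcal U$ would contradict (b). ∎

In particular, the $c_i(t)$ are distinct for small $t\ne0$, and each $c_i$ is divisible by $\epsilon$. We now introduce the rescaled coordinate
$$\xi=x/\epsilon.$$
For small $t\ne0$, a point whose coordinates $(\xi,u_i)$ lie in a given compact subset of $\mathbb C\times\mathbb C^*$ is close to $F_i$.

**Lemma 3.4.** *Let $|h|\le n$. Express $\sigma^h$ using coordinates $(\xi,u_0)$ on the source and $(\xi,u_h)$ on the target. As $t\to0$, it converges uniformly on compact subsets of $\mathbb C\times\mathbb C^*$ to a map*
$$(\xi,u)\mapsto(\xi+h,\ \kappa_hu),\qquad\kappa_h\neq0.$$

*Proof.* The map $\sigma^h:F_0\to F_h$ takes $o_0$ to $o_h$ and $o_{-1}$ to $o_{h-1}$. This gives the second coordinate.

For the first, consider $y=x\circ\sigma^h$, which is holomorphic near $Z=F_{-1}\cup F_0\cup F_1$. All the $c_i$ vanish in $A=\mathbb C\{t\}/(\epsilon)$, so over $A$ our family is a product. As $Z$ is compact, connected and reduced, the restriction of $y$ to $Z\times\operatorname{Spec}A$ is an element of $A$. Lift it to a function $\gamma(t)$.

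Near any point of $F_0$, the subspace $Z\times\operatorname{Spec}A$ has ideal $(x,\epsilon)$. So locally
$$y=\gamma+gx+g'\epsilon$$
with $g$ and $g'$ holomorphic. Since $x,\epsilon$ is a regular sequence, $g$ and $g'$ are unique modulo $(x,\epsilon)$. Their restrictions to $F_0$ therefore patch together, and are constants $g_0$ and $g'_0$.

We find these constants by comparing critical values. Let $i=-1$ or $0$. On the fiber over $t$, the function $y=x\circ\sigma^h$ has exactly one critical point near $o_i$. It is nondegenerate, with critical value $c_{i+h}$. Taking $t=0$ shows that $g_0\ne0$. On the other hand, near $o_i$ we have
$$y=\gamma+g\,u_iv_i+\epsilon\,(g\,c_i/\epsilon+g').$$
For every small $t$, the function $g\,u_iv_i$ has a nondegenerate critical point at the origin, with value $0$. The critical point of $y$ thus lies at distance $O(|\epsilon|)$ from the origin, and
$$c_{i+h}=\gamma+\epsilon\,(g_0i+g'_0+o(1)).$$
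Hence $\epsilon$ divides $\gamma$, and we may take $\gamma=0$ from the start. Lemma 3.3 then gives $g_0i+g_0'=i+h$ for $i=-1,0$. So $g_0=1$ and $g'_0=h$, and $y/\epsilon=g\xi+g'$ tends to $\xi+h$. ∎

**3.3. The curve as a graph.**

*Proof of Proposition 3.1.* Let $p=T\cap\tilde S$. Since $T$ is simply connected, $f$ lifts near $T$ to a map $\tilde f$ into $\tilde{\mathcal U}$. Choose the lift with $\tilde f(p)\in F_0$. The image of $T$ is connected and has at most $k\le n$ components, so it lies in $\Gamma$. We may thus pull back $x$ and the $u_i$ to a neighborhood of $T$, keeping their names.

The section $S$ meets $F$ transversely at a smooth point. So $x$ is a local coordinate on $\tilde S$ at $p$, and $u_0(p)\ne0,\infty$. Near $T$, the fiber of the map $(x,t)$ over the origin is therefore exactly the compact set $T$. Hence there is a connected neighborhood $\mathcal D$ of $T$ that is mapped properly by $(x,t)$ onto a small bidisc. The surface $\mathcal C$ is normal, so $\mathcal D$ is irreducible.

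A point $(x,0)$ with $x\ne0$ has just one preimage, and the map is a local isomorphism there. So the map has degree one. Over $t\ne0$ it is finite, since $\mathcal D_t$ contains no compact curve, and so it is an isomorphism there. This says that $\tilde f_t$ is a *section* of the function $x$ over a disc. In particular $\tilde f_t$ is an immersion, and so is $f_t$.

Along this section we have $u_iv_i=x-c_i$ near $x=c_i$. So exactly one of $u_i$ and $v_i$ vanishes at $x=c_i$, and it does so simply. These functions are meromorphic on the bidisc, so which one vanishes is independent of $t$ for small $t\neq0$. Let $M$ consist of the $i\in[-N,N]$ for which $u_i$ vanishes, together with all $i<-N$.

By (2), the zeros of $u_0$ for $t\neq0$ are the $c_m$ with $m\in M$, $m\ge0$. Its poles are the $c_l$ with $l\notin M$, $l<0$. All of these are simple. Moreover $u_0$ has neither a zero nor a pole along the divisor $t=0$ of the bidisc. This determines $u_0$ up to a unit. Using (2) again, we obtain
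$$u_i=w(x,t)\,\frac{\prod_{m\in M,\ m\ge i}(x-c_m)}{\prod_{l\notin M,\ l<i}(x-c_l)},\tag{3}$$
where $w$ is a holomorphic unit on the bidisc, independent of $i$. At $t=0$ this reads $u_0=w(x,0)\,x^{P_0-Q_0}$. Since $u_0(p)\neq0,\infty$, we get $P_0=Q_0$, so $M$ is a Maya diagram.

Let $k_i$ be the degree of $T$ over $F_i$. For general $\mu\in\mathbb C^*$, it is the number of solutions of $u_i=\mu$ on $\mathcal D_t$ that tend to $T$. Clearing denominators in (3), we see that it equals the order of vanishing at $x=0$ of
$$w(x,0)\,x^{P_i}-\mu x^{Q_i}.$$
Thus $k_i=P_i$ for $i\ge0$, and $k_i=Q_i$ for $i\le0$. In particular the $k_i$ determine $M$. Finally,
$$k=\sum_{i>0}P_i+\sum_{i\le0}Q_i,$$
which is the number (1) of inversions of $M$. ∎

**3.4. Locating the double points.** We say that a piece of curve depending on $t$ *converges* to a smooth germ if both are graphs of holomorphic functions on a fixed disc, and the functions converge uniformly. If two pieces converge to germs crossing transversely, then for small $t$ they meet at a point tending to the crossing.

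Substituting $x=\epsilon\xi$ in (3) gives
$$u_i=\epsilon^{-i}\,w(\epsilon\xi,t)\,\frac{\prod_{m\in M,\ m\ge i}(\xi-c_m/\epsilon)}{\prod_{l\notin M,\ l<i}(\xi-c_l/\epsilon)},\tag{4}$$
and the numbers $c_j/\epsilon$ tend to the distinct integers $j$. Below, $\psi$ and $\psi'$ denote functions of $(\xi,t)$ that are holomorphic and nonzero near the relevant point $(j,0)$.

*Proof of Proposition 3.2.* By (1), we have $-n\le l<m\le n$. Put $h=m-l$. Let $B$ be the piece of the image of $\tilde f_t$ where $\xi$ is near $l$, and let $B'$ be the piece of the image of $\tilde f'_t$ where $\xi$ is near $m$. We show that $\sigma^hB$ meets $B'$. There are three cases.

*Case 1: $0\le l<m$.* By (4), we have $u_0=\psi$ on $B$. So in the coordinates $(\xi,u_0)$, the piece $B$ converges to the graph of a nonvanishing function of $\xi$ near $l$. By Lemma 3.4, in the coordinates $(\xi,u_h)$, the piece $\sigma^hB$ converges to the graph of a nonvanishing function of $\xi$ near $m$.

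Since $1\le h\le m$ and $m\in M'$, formula (4) on $B'$ reads
$$\epsilon^hu_h=(\xi-c_m/\epsilon)\,\psi'.$$
By the implicit function theorem, for small $t$ this defines $\xi$ as a function of $u_h$ on any given bounded set. That function tends to the constant $m$. So $B'$ converges to the line $\xi=m$, which crosses the graph transversely. At the resulting intersection, $\xi$ tends to $l$ on $B$ and to $m$ on $B'$.

*Case 2: $l<m<0$.* Now $u_0=\psi'$ on $B'$. In the coordinates $(\xi,u_{-h})$, the piece $\sigma^{-h}B'$ therefore converges to the graph of a nonvanishing function of $\xi$ near $l$. Since $l<-h$ and $l\notin M$, formula (4) on $B$ reads
$$\epsilon^h/u_{-h}=(\xi-c_l/\epsilon)\,\psi.$$
So $B$ converges to the line $\xi=l$, and we conclude as in Case 1.

*Case 3: $l<0\le m$.* Here we use the charts $U_l$ and $U_m$ without rescaling. On $B$, formula (4) and the relation $u_lv_l=x-c_l$ give
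$$u_l=\epsilon^{|l|}\psi,\qquad \xi-c_l/\epsilon=\epsilon^{|l|-1}v_l\,\psi.$$
Since $|l|\ge1$, the second equation defines $\xi$ as a holomorphic function of $(v_l,t)$ near $(0,0)$. The first then shows that $B$ converges to the germ at $o_l$ of the $v_l$-axis, which is $F_{l+1}$.

On $B'$, using $v_m=1/u_{m+1}$, we get in the same way
$$v_m=\epsilon^{m+1}\psi',\qquad \xi-c_m/\epsilon=\epsilon^mu_m\,\psi'.$$
So $B'$ converges to the germ of $F_m$ at $o_m$.

Thus $\sigma^hB$ and $B'$ converge to the two branches $F_{m+1}$ and $F_m$ of the chain at $o_m$. They meet at a point tending to $o_m$. At the corresponding points of $B$ and $B'$ we have $v_l\to0$ and $u_m\to0$ respectively. By the displayed equations, $\xi$ tends to $l$ on $B$ and to $m$ on $B'$.

In each case, projecting to $\mathcal U$ gives the required points. ∎

## 4. Proofs of the main results

*Proof of Theorem 1.2.* Let $\mathcal M$ be the relative coarse moduli space of genus zero stable maps of class $\beta$, over the space of configurations of nine distinct points. It is proper over that space. Call a stable map *good* if it is the normalization of a nodal rational curve. This is an open condition, so the configurations carrying a map that is not good form a Zariski closed set. It suffices to show that this set misses the configuration defining $X_t$, for all small $t\neq0$.

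Suppose not. Then it contains our whole disc of configurations. After a finite base change we obtain a family $f$ as in Section 2.2 in which no $f_t$ is good. We show that $f_t$ is good for small $t\neq0$, which is a contradiction.

The map $f_t$ is an immersion near the trees by Proposition 3.1, and elsewhere because $f_0$ is. It is birational onto its image, which has arithmetic genus $n$. Call an unordered pair $\{z,z'\}$ of distinct points of $C_t$ a *double pair* if $f_t(z)=f_t(z')$. Let $I(z,z')\ge1$ be the intersection multiplicity of the two corresponding branches. All branches are smooth, so the genus formula says that
$$\sum I(z,z')=n,\tag{5}$$
where the sum runs over all double pairs.

Apply Proposition 3.2 with $f'=f$. Each inversion $(l,m)$ of the diagram of each tree gives a double pair. These pairs are distinct, since different trees have disjoint neighborhoods, and the limiting values of $\xi$ recover $l$ and $m$. Their number is the sum of the degrees of the trees, which is $n$. By (5), there are no other double pairs, and each has $I(z,z')=1$.

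It remains to exclude three branches through one point. These would give three points of $C_t$, any two of which form one of the double pairs just found. The three points would then lie in a single disc $\mathcal D_t$, and at each of them $\xi$ would be within $1/3$ of an integer. Of any two of these three integers, exactly one would belong to $M$. This is impossible.

So the singularities of the image are exactly $n$ nodes. ∎

*Proof of Theorem 1.1.* By [GP, Theorem 4.1 and Lemma 4.3], the invariant is enumerative if $e>0$ or if some $a_i$ equals $1$ or $2$. Otherwise $e=0$, and at most nine of the $a_i$ are nonzero.

Adding or removing a general point of multiplicity zero does not change the invariant [GP, property (P4)]. It does not change the curves either: by [GP, Section 4] the stable maps are finite in number and are normalizations of rational curves, and a general point misses them. So we may assume $r=9$, and our class is a class $\beta$ with $-K\cdot\beta=1$.

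By Theorem 1.2, each stable map is an immersion of $\mathbb P^1$ without automorphisms. Its normal bundle is $\mathcal O(-1)$, which has no cohomology. The moduli space is therefore a finite reduced scheme of the expected dimension, and the invariant is its number of points.

Finally, [BL, Theorem 1.2] states that for any section $S$ of $X_0$, the genus zero invariant of $S-nK$ is the coefficient of $q^n$ in $\prod(1-q^m)^{-12}$. Taking $S=E_9$ gives the formula. ∎

*Proof of Theorem 1.3.* We saw that for small $t\neq0$, all stable maps of class $\beta$ to $X_t$ are good. Their normal bundles have no cohomology, so $\mathcal M$ restricts to a finite unramified cover of a small punctured disc. By the formula of [BL], the degree of this cover is the number of $12$-tuples of partitions of total size $n$.

After a finite base change, the sheets of the cover extend to families as in Section 2.2. Order the branches at the node of each $F^j$. Proposition 3.1 then assigns to each sheet a $12$-tuple of partitions of total size $n$, where a fiber with no tree receives the empty partition. The assertions about the limit and the nodes were proved above. It remains to show that the assignment is injective.

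Suppose that two different sheets $f$ and $f'$ have the same diagrams. For each inversion $(l,m)$, apply Proposition 3.2 to $(f,f')$ and to $(f',f)$. This gives two pairs $(z,z')\in C_t\times C'_t$ with $f_t(z)=f'_t(z')$. The values of $\xi$ tend to $(l,m)$ for one pair and to $(m,l)$ for the other. We obtain $2n$ distinct pairs in all. The two image curves are distinct and irreducible, so their intersection number is at least $2n$. But it equals $\beta^2=2n-1$, a contradiction. ∎
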